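# The approximability of uniform buy-at-bulk network design is Θ(log n / log log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the approximability of uniform multicommodity buy-at-bulk network design up to a constant factor. We give an O(log n / log log n)-approximation algorithm, and we show that approximation within c·log n / log log n is NP-hard under randomized reductions, for some c > 0. The previous bounds were O(log n) and Ω(log^{1/4−ε} n). The algorithm does not read the cost function: it returns one routing that meets the bound for all concave costs simultaneously. The hardness holds for a known cost function, even a single cable type. In minor-free graphs and doubling metrics, the algorithm is a simultaneous O(1)-approximation.

## 1. Introduction

An instance consists of an undirected $n$-vertex graph $G=(V,E)$ with positive edge lengths $w_e$, and $k$ pairs $(s_j,t_j)$ with positive integer demands $c_j$. A *routing* $\mathcal P$ chooses an $s_j$–$t_j$ path for each $j$. If $x_e$ is the total demand routed through $e$, then
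$$\mathrm{cost}_f(\mathcal P)=\sum_e w_e f(x_e).$$
The function $f$ belongs to the class $\mathcal F$ of concave nondecreasing functions with $f(0)=0$. Write $\mathrm{OPT}_f$ for the minimum cost. A routing is a *simultaneous $\rho$-approximation* if $\mathrm{cost}_f(\mathcal P)\le\rho\,\mathrm{OPT}_f$ for every $f\in\mathcal F$.

### Previous results

For a single sink, Guha, Meyerson and Munagala [GMM] gave a constant approximation. Goel and Estrin [GE] introduced simultaneous approximation. Goel and Post [GP] obtained a simultaneous O(1)-approximation for a single sink. They asked about lower bounds, about more general settings, and about the gap between the simultaneous ratio and the ratio for a fixed $f$.

For general pairs, the best bounds for a fixed $f$ date from 2003–2004.

- **Upper bound.** The ratio $O(\log n)$, or $O(\log k)$, follows from Awerbuch and Azar [AA] and the tree embeddings of Fakcharoenphol, Rao and Talwar [FRT].
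- **Lower bound.** Andrews [A] proved $\Omega(\log^{1/4-\varepsilon}n)$ hardness unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})$. For the nonuniform problem, in which each edge has its own cost function, he proved $\Omega(\log^{1/2-\varepsilon}n)$.

Gholami and Hajiaghayi [GH] give a current account. For the nonuniform problem they prove an $O((\log k/\log\log k)^2)$ approximation and an $\Omega(\log k/\log\log k)$ integrality gap, but no new hardness.

### New results

Logarithms are binary. Let $\Phi(x)=\log x/\log\log x$ for $x\ge16$, and $\Phi(x)=2$ otherwise.

**Theorem 1.** A randomized polynomial-time algorithm finds, with high probability, a simultaneous $O(\Phi(\min\{n,k\}))$-approximation. The ratio is $O(1)$ if $G$ excludes a fixed minor, or if its shortest-path metric has bounded doubling dimension.

**Theorem 2.** There is a constant $c>0$ such that uniform buy-at-bulk has no polynomial-time $c\,\Phi(n+k)$-approximation unless $\mathrm{NP}=\mathrm{ZPP}$, and no randomized one unless $\mathrm{NP}\subseteq\mathrm{BPP}$. This holds for unit lengths, unit demands, and $f(x)=\min\{x,1\}+x/U$, where the integer $U$ is part of the input.

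For integers $x\ge 0$, this $f$ satisfies $\lceil x/U\rceil\le f(x)\le2\lceil x/U\rceil$. So Theorem 2 also holds for a single cable type of capacity $U$. It improves the known hardness of the nonuniform edge-cost problem as well.

Together, the theorems show that knowing $f$ improves the worst-case ratio by only a constant factor. To my knowledge, the constant ratio for planar graphs is new even for a fixed $f$.

The simultaneous bound is also optimal without any complexity assumption.

**Proposition 3.** There are instances on which every routing has simultaneous ratio $\Omega(\Phi(n))$.

*Proof.* Take a connected graph with $m\ge n\log n$ edges and girth $g=\Omega(\Phi(n))$ [ES]. Give each edge length one and put a unit demand between its ends. A routing that uses at least $m/2$ edges has ratio at least $m/(2n)$ for $f(x)=\min\{x,1\}$. Any other routing sends at least $m/2$ demands along paths of length at least $g-1$, so it has ratio at least $(g-1)/2$ for $f(x)=x$. ∎

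### Ideas and their sources

The algorithm uses the rent-or-buy basis and geometric layers of [GE, GP]. Spanners were applied to a single cable type by Mansour and Peleg [MP], and layer by layer to the online single-sink problem by Gupta, Ravi, Talwar and Umboh [GRTU]. With general pairs, the difficulty is that a path may use many components of each layer. Lemma 5 reduces this to one component. It uses the moat growing of [GW] in the budgeted form of [BHM].

The hardness proof has two steps.

1. Section 3 obtains the full gap when some edges are free to buy. It follows Andrews's scheme of random canonical paths and high girth. It adds a closure argument similar to the use of stopping sets in coding theory.
2. Section 4 makes the free edges cheap by sharing them among many copies of the instance, in such a way that no copy offers a shortcut to another. The gluing is a finite quotient of Davis's construction for graph products of groups [D]. A ten-dimensional representation, in the spirit of Tits's representation of Coxeter groups, keeps its size polynomial.

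## 2. The algorithm

Assume that $G$ is connected and $s_j\ne t_j$. Let $d$ be the shortest-path metric. For $F\subseteq E$, let $d_{/F}$ be the distance when the edges of $F$ have length zero, and put
$$R(F)=\sum_j c_j\,d_{/F}(s_j,t_j).$$
Components of an edge set include isolated vertices. The *rent-or-buy* problem has $f(x)=\min\{x,M\}$, and its optimum is denoted $\mathrm{OPT}_M$.

A *$(\sigma,\beta)$-spanner* for $T\subseteq V$ is an edge set with two properties. It contains a $u$–$v$ path of length at most $\sigma d(u,v)$ for all $u,v\in T$. Its total length is at most $\beta\,\mathrm{mst}(T)$, where $\mathrm{mst}(T)$ is the length of a minimum spanning tree of $(T,d)$.

**Theorem 4.** Suppose we have a $\lambda$-approximation for rent-or-buy and can compute a $(\sigma,\beta)$-spanner for every set of at most $4k$ vertices. Then we can compute a simultaneous $144\lambda\max\{\sigma,\beta\}$-approximation with polynomial overhead.

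### 2.1 One component suffices

**Lemma 5.** Given $F\subseteq E$, we can compute $F'\subseteq E$ with $w(F')\le3w(F)$ and the following property. For any $s,t\in V$ we can find $a,b$ in the same component of $F'$ such that
$$d(s,a)+d(b,t)\le2d_{/F}(s,t).$$

*Proof.* Contract each component of $F$ to a *node*. Give the node a budget equal to the total length of the component.

Initially each node is a cluster. A cluster is *active* while one of its nodes has budget left. Each active cluster $S$ raises a variable $y_S$ at unit rate, paying from the budget of one such node. When an edge $e$ between different clusters satisfies $\sum_{S:\,e\text{ leaves }S}y_S=w_e$, add it to a forest $T$ and merge the two clusters. Stop when no cluster is active. There are $O(n)$ events, and throughout,
$$\sum_{S:\,e\text{ leaves }S}y_S\le w_e\quad\text{for all }e. \tag{1}$$

Now prune $T$. While exactly one edge of $T$ leaves some cluster that was inactive at some time, delete that edge. Let $F'=F\cup T$.

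*Length.* At any time in the process, the edges of the final $T$ form a forest on the current clusters, and no inactive cluster is a leaf of this forest. So the active clusters have average degree at most two. Integrating over time gives $w(T)\le2\sum_Sy_S\le2w(F)$.

*Connectivity.* Suppose that at some time nodes $u,v$ lie in one cluster and both have budget left. Then their path in $T$ survives pruning. Otherwise, consider the first edge deleted from this path. The path crosses the responsible cluster $S$ exactly once, so $S$ contains exactly one of $u,v$. Thus $S$ was a cluster only before $u$ and $v$ were merged. It was therefore never inactive, a contradiction.

*Choice of $a,b$.* Let $\pi$ be a shortest path between the nodes of $s$ and $t$, so that $w(\pi)=d_{/F}(s,t)$. Let $\tau$ be the first time at which all nodes of $\pi$ lie in one cluster, or the end of the process if there is no such time. Call a node of $\pi$ *live* if it has budget left at time $\tau$.

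Before $\tau$, the nodes of $\pi$ pay only for clusters that some edge of $\pi$ leaves. By (1), they spend at most $w(\pi)$ in total. Hence the non-live components on $\pi$ have total length at most $w(\pi)$.

Expand $\pi$ to an $s$–$t$ path in $G$. If no node is live, then $d(s,t)\le2w(\pi)$ and we take $a=b=s$. Otherwise, let $a$ be the vertex where the path enters the first live component, and $b$ the vertex where it leaves the last one. These vertices are connected in $F'$. The parts of the path before $a$ and after $b$ have total length at most $2w(\pi)$. ∎

### 2.2 Proof of Theorem 4

Let $\bar c=\sum_jc_j$. On $\{0,\dots,\bar c\}$, every $f\in\mathcal F$ equals $\sum_{M=1}^{\bar c}\mu_M\min\{x,M\}$ for some $\mu_M\ge0$. Then $\mathrm{OPT}_f\ge\sum_M\mu_M\mathrm{OPT}_M$. So it suffices to prove the guarantee for each function $\min\{x,M\}$ with $1\le M\le\bar c$.

**Layers.** Run the rent-or-buy algorithm for every power of two $M\le2\bar c$. In each run, the set $F$ of edges with load at least $M$ satisfies $Mw(F)+R(F)\le\lambda\mathrm{OPT}_M$. Collect these sets, together with $E$ and $\varnothing$.

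For each set, round $w(F)$ and $R(F)$ up to powers of two, leaving zero unchanged. Keep one set for each Pareto-minimal rounded pair. This gives sets $F_0,\dots,F_m$ with rounded values
$$B_0>B_1>\dots>B_m=0,\qquad 0=R_0<R_1<\dots<R_m.$$
Since the nonzero values are powers of two,
$$\sum_{l\ge i}B_l\le2B_i,\qquad\sum_{l\le i}R_l\le2R_i. \tag{2}$$
Rounding $M$ up to a power of two at most doubles $\mathrm{OPT}_M$. So for every $M$ there is an $i$ with
$$MB_i+R_i\le4\lambda\mathrm{OPT}_M. \tag{3}$$
Apply Lemma 5 to each $F_i$ to obtain $F_i'$.

**Itineraries.** Fix a pair $(s,t)=(s_j,t_j)$ and put $L=d(s,t)$. Let $a_i,b_i$ be its vertices from Lemma 5 in layer $i$. Put $r_i=r_i(j)=d(s,a_i)+d(b_i,t)$. Then
$$\sum_jc_j\,r_i(j)\le2R_i. \tag{4}$$
We have $r_0=0$, so $a_0=s$ and $b_0=t$. Also $F_m'=\varnothing$, so $a_m=b_m$ and $r_m\ge L$. Let $h\ge1$ be the first index with $r_h>L/3$. The pair will visit
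$$a_0,a_1,\dots,a_{h-1},b_{h-1},\dots,b_1,b_0.$$
For $i\le h-2$, the hops $a_ia_{i+1}$ and $b_{i+1}b_i$ have *level* $i$. Their total distance is at most $r_i+r_{i+1}$. The middle hop $a_{h-1}b_{h-1}$ has level $h-1$. Its distance is at most $r_{h-1}+L\le r_{h-1}+3r_h$. Thus, for every $i$,
$$\text{the level-}i\text{ hops of a pair have total distance at most }r_i+3r_{i+1}. \tag{5}$$

**Connecting a level.** For $i<m$, let $W=F_i'\cup F_{i+1}'$, so that $w(W)\le\frac92B_i$. A middle hop of level $i$ has both ends in one component of $W$.

Any other level-$i$ hop has $r_i,r_{i+1}\le L/3$, so its distance is at most $2L/3$. The components containing its ends each have total length at least $2L/3$. This is because one contains $a_i,b_i$ and the other contains $a_{i+1},b_{i+1}$.

Regard the level-$i$ hops of all pairs as edges between components of $W$. Take a rooted spanning forest of this graph and charge each forest hop to its child component. The forest hops have total distance at most $w(W)$. Adding shortest paths for them to $W$ gives an edge set of length at most $9B_i$ that connects the ends of every level-$i$ hop.

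Group the at most $4k$ ends of level-$i$ hops by the components of this edge set. By tree doubling, the values $\mathrm{mst}(T)$ of the groups sum to at most $18B_i$. Let $H_i$ be the union of $(\sigma,\beta)$-spanners for the groups. Then $w(H_i)\le18\beta B_i$.

Route each level-$i$ hop along a shortest path in $H_i$. Finally, remove cycles from the resulting walks, which only decreases loads.

**Cost.** Fix $M$ and take $i$ from (3). By (2), the edges of $\bigcup_{l\ge i}H_l$ cost at most $36\beta MB_i$. All other edges carry only hops of level below $i$. By (2), (4) and (5), they cost at most
$$2\sigma\sum_{l<i}(R_l+3R_{l+1})\le14\sigma R_i.$$
The theorem now follows from (3). ∎

### 2.3 Proof of Theorem 1

Multicommodity rent-or-buy has a randomized O(1)-approximation [GKPR]. By repetition, all our calls succeed with high probability. It remains to supply spanners. In each case we build a spanner on the vertex set $T$ and replace its edges by shortest paths in $G$.

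- **General graphs.** For each integer $t\ge2$, every $p$-point metric has a polynomial-time computable $(O(t),O(p^{1/t}))$-spanner [CW]. Use $p\le\min\{n,4k\}$ and $t=\lceil2\Phi(p)\rceil$. Then $p^{1/t}=O(1+\sqrt{\log p})$, so both parameters are $O(\Phi(p))$.
- **Bounded doubling dimension.** Here $(2,O(1))$-spanners are computable in polynomial time [Go].
- **Excluded minor.** If $G$ is $K_r$-minor-free, Steiner point removal [CCL+] constructs a weighted $K_r$-minor-free graph on $T$ whose distances lie between $d$ and $O_r(1)\,d$. Its greedy spanner of stretch $3/2$ has length $O_r(1)$ times its minimum spanning tree [BLW]. ∎

## 3. Hardness with free edges

Let $\varphi$ be a 3SAT formula of sufficiently large size $N$, and set $\alpha=\lceil\Phi(N)\rceil$. Then $(\log N)^{O(1)}=\alpha^{O(1)}$ and $\alpha^{O(\alpha)}=N^{O(1)}$.

We construct a loopless multigraph $I$ with unit lengths, in which each edge is either *free* or *paid*. For a set $P$ of paid edges, $I[P]$ denotes the subgraph consisting of $P$ and all free edges.

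**Proposition 6.** There is a randomized polynomial-time algorithm that, given $\varphi$, either aborts or outputs the following: a graph $I$ of maximum degree $\alpha^{O(1)}$, integers $B$ and $U=\alpha^{O(1)}$, and a set $\mathcal D$ of $UB$ vertex pairs. The graph has at most $\alpha^{O(1)}B$ free edges. Moreover:

- If $\varphi$ is satisfiable, every output has a set $P$ of $B$ paid edges such that every pair has distance $O(1)$ in $I[P]$.
- If $\varphi$ is unsatisfiable, then with probability at least $2/3$ there is an output and it has this property: for every set $P$ of at most $\alpha B$ paid edges, at least half of the pairs have distance more than $7\alpha$ in $I[P]$.

We use the following low-error PCP theorem ([RS, AS, DFKRS]; see [DHK, §1]).

> There is an absolute constant $q$ such that, for every fixed $b$, 3SAT reduces in polynomial time to constraint systems with $q$ variables per constraint, over an alphabet $\Sigma$ of size $(\log N)^{O(1)}$. Satisfiable formulas give satisfiable systems. For unsatisfiable formulas, every assignment satisfies at most a $(\log N)^{-b}$ fraction of the constraints.

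Take $b=2q+1$, so that the soundness is at most $\alpha^{-2q-1}$. By padding, each constraint has exactly $q$ distinct variables. We may assume that each constraint has a satisfying assignment. Otherwise $\varphi$ is evidently unsatisfiable, and we output a trivial instance with disconnected pairs.

Let $m$ be the number of constraints, and let $d_x\ge1$ be the number that contain the variable $x$.

### 3.1 Construction

Put $U=|\Sigma|$ and $\Delta=qU^q$. Fix an integer constant $C$ with $\Delta\le\alpha^C$, and put
$$p=C+4,\qquad\kappa=p\Delta,\qquad D=6\kappa+\alpha^2,\qquad R=14\alpha.$$
Let $Z=\alpha^{C'\alpha}$, where the integer constant $C'\ge2$ is large enough that
$$Z\ge40R\,\kappa^{2R}D^{R+1}.$$
Then $Z=N^{O(1)}$ and $Z/\alpha\ge\sqrt N$.

For each variable $x$ and each $a\in\Sigma$, create a *bundle* $(x,a)$ of $n_x=d_xZ$ paid edges. All paid edges are vertex-disjoint, and each has a designated tail and head. Put $B=\sum_xn_x=qmZ$.

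For each constraint, create $qUZ$ *demands*. Each demand is a pair $(s,t)$ of new vertices. Thus $|\mathcal D|=UB$.

A demand has one *route* for each satisfying assignment $(a_1,\dots,a_q)$ of its constraint, whose variables are $x_1,\dots,x_q$. The route consists of $q$ *segments*, each with $p$ *slots*. Every slot of the $i$-th segment independently picks a uniformly random edge of the bundle $(x_i,a_i)$.

Join the $qp$ picked edges into an $s$–$t$ walk using $qp+1$ new free edges. These go from $s$ to the first tail, from each head to the next tail, and from the last head to $t$. The demand *owns* these free edges.

Each demand has at most $\kappa$ slots. The bundle $(x,a)$ has at most $\Delta n_x$ segments, and hence at most $\kappa n_x$ slots. The number of free edges is at most $\alpha^{O(1)}B$.

If the system has a satisfying assignment, let $P$ be the union of the corresponding bundles. Then $|P|=B$, and every demand has a route of length $2qp+1$ in $I[P]$. This proves the first assertion of Proposition 6.

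### 3.2 Three likely events

Let $J$ be the bipartite multigraph whose nodes are the demands and the paid edges, with one link for each slot. Call a demand *clean* if the nodes within distance $R$ of it induce a tree in $J$. Two parallel links count as a cycle. Put $h_x=n_x/\alpha$.

**Lemma 7.** With probability at least $2/3$, all of the following hold.

1. In each bundle $(x,a)$, no set of at most $2h_x$ edges contains all the picks of $h_x$ segments.
2. $J$ has maximum degree at most $D$.
3. At least three quarters of the demands are clean.

*Proof.* For a given bundle, item 1 fails with probability at most
$$\binom{n_x}{2h_x}\binom{\Delta n_x}{h_x}\Big(\frac2\alpha\Big)^{ph_x}\le\left[\Big(\frac{e\alpha}2\Big)^2e\Delta\alpha\Big(\frac2\alpha\Big)^{p}\right]^{h_x}\le2^{-h_x}\le 2^{-\sqrt N}.$$
A paid edge is picked at most $\kappa$ times in expectation. By the Chernoff bound, it is picked more than $D$ times with probability at most $2^{-D}\le2^{-\alpha^2}$. There are $N^{O(1)}$ bundles and paid edges, so items 1 and 2 hold with probability $1-o(1)$.

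We next count cycles of $J$ through $j$ demands. Choose the first demand and its entry and exit slots in at most $|\mathcal D|\kappa^2$ ways. For each later demand, choose an entry slot belonging to the same bundle $(x,a)$ as the previous exit slot. There are at most $\kappa n_x$ choices, and the two slots pick the same edge with probability $1/n_x$. Then choose its exit slot in at most $\kappa$ ways. The cycle closes with probability at most $1/Z$.

These coincidences involve disjoint pairs of slots, so they are independent. The expected number of such cycles is therefore at most $|\mathcal D|\kappa^{2j}/Z$. By Markov's inequality, with probability at least $9/10$ there are at most $10R|\mathcal D|\kappa^{2R}/Z$ cycles of length at most $2R$.

The radius-$R$ ball of an unclean demand contains such a cycle, formed by a breadth-first tree and one more link. Given item 2, a cycle lies in at most $D^{R+1}$ of these balls. Item 3 follows from the choice of $Z$. ∎

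The algorithm aborts if item 2 fails. Otherwise $I$ has maximum degree at most $D+1$.

### 3.3 Soundness

Assume that $\varphi$ is unsatisfiable and that the three events hold. Fix $P$ with $|P|\le\alpha B$. Call the bundle $(x,a)$ *heavy* if $P$ contains more than $h_x$ of its edges, and *light* otherwise.

Enlarge $P$ to a set $\bar P$ as follows. First add all edges of heavy bundles. Then, while some segment has exactly one distinct picked edge outside the set, add that edge. At the end,
$$\text{no segment has exactly one distinct picked edge outside }\bar P. \tag{6}$$

In a light bundle, each step adds one edge and completes a new segment. After $h_x$ steps we would contradict item 1 of Lemma 7. So $\bar P$ contains at most $2h_x$ edges of this bundle. By item 1 again, it contains fewer than $h_x$ of the bundle's segments.

Call a demand *served* if one of its routes lies in $I[\bar P]$.

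**Lemma 8.** At most one quarter of the demands are served.

*Proof.* The set $\bar P$ contains at most $\sum_xUh_x=|\mathcal D|/\alpha$ segments of light bundles. Apart from the demands of these segments, every served demand has a route that uses only heavy bundles.

Let $L_x=\{a:(x,a)\text{ is heavy}\}$. From $\sum_x|L_x|h_x\le\alpha B$ we get $\sum_xd_x|L_x|\le q\alpha^2m$. So at most $m/8$ constraints contain a variable with $|L_x|>8q\alpha^2$.

Assign to each $x$ an independent uniform value from $L_x$, or an arbitrary value if $L_x$ is empty. Any remaining constraint that can be satisfied from the lists is then satisfied with probability at least $(8q\alpha^2)^{-q}$. By PCP soundness, such constraints form at most a $(8q)^q/\alpha$ fraction of all constraints.

Every constraint has the same number of demands. The served fraction is therefore at most $1/\alpha+1/8+(8q)^q/\alpha\le1/4$. ∎

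**Lemma 9.** If a clean demand $\delta=(s,t)$ has distance at most $7\alpha$ in $I[\bar P]$, then it is served.

*Proof.* Let $\pi$ be a shortest $s$–$t$ path in $I[\bar P]$. Each vertex of $I$ belongs to one node of $J$, as a terminal of a demand or as an end of a paid edge. Traversing a paid edge does not change this node. Traversing a free edge moves it by at most two links, through the owner of that edge.

Hence every owner of an edge of $\pi$ lies within distance $R$ of $\delta$ in $J$, as do all paid edges picked by that owner. This ball is a tree. Root it at $\delta$.

Among the owners of edges of $\pi$, choose a deepest one, $\delta'=(s',t')$. Its slots pick distinct edges, so its routes are internally disjoint $s'$–$t'$ paths. Let $\Theta$ be their union. If $\delta'=\delta$, then all free edges of $\pi$ are owned by $\delta$. So $\pi$ is one of its routes, and we are done.

Otherwise, let the paid edge $e$ be the parent of $\delta'$ in the tree. Every other paid edge $e'$ of $\Theta$ is a child of $\delta'$. Any other demand that picks $e'$ is deeper than $\delta'$, so it owns no edge of $\pi$. Consequently, at every vertex of $\Theta$ other than the ends of $e$, all incident edges of $\pi$ belong to $\Theta-e$.

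The path $\pi$ uses an edge of $\Theta-e$, and neither $s$ nor $t$ lies in $\Theta$. So $\pi$ has a subpath in $\Theta-e$ joining the two ends of $e$. This subpath must traverse all the rest of the route through $e$. All other paid edges of that route are therefore in $\bar P$, and (6) gives $e\in\bar P$. Replacing the subpath by $e$ shortens $\pi$, a contradiction. ∎

At least half of the demands are both clean and unserved. Since $P\subseteq\bar P$, Proposition 6 follows. ∎

## 4. Sharing the free edges

**Proposition 10.** Let $I$ be a loopless multigraph with free and paid edges and maximum degree at most $D$, where $D\ge2$. Suppose it has $m_0\ge2$ free edges. Let $Q\ge2$ be a power of two and $g\ge1$ an integer.

In time polynomial in $|I|$ and $(DQ)^g$, we can construct a multigraph $G$, a set $\Omega$, and vertices $v^\gamma$ of $G$ for $v\in V(I)$ and $\gamma\in\Omega$, with the following properties. The vertices $v^\gamma$ need not be distinct.

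**(a)** For every paid edge $e=uv$ and every $\gamma$, $G$ has a separate edge $e^\gamma=u^\gamma v^\gamma$. It has at most $3m_0|\Omega|/Q$ other edges, called *shared*. For every free edge $uv$ and every $\gamma$, a path of three shared edges joins $u^\gamma$ to $v^\gamma$.

**(b)** For $H\subseteq E(G)$, let $H_\gamma=\{e\text{ paid}:e^\gamma\in H\}$. If $H$ contains an $s^\gamma$–$t^\gamma$ path with at most $g$ edges, then $s$ and $t$ have distance at most $4g+3$ in $I[H_\gamma]$.

### 4.1 A group

The *letters* are the vertices and the free edges of $I$. They form a bipartite graph $\Lambda$, in which each free edge is adjacent to its two ends. Two letters *clash* if they are distinct and nonadjacent.

For each letter $x$, let $A_x$ be a copy of the additive group of $\mathbb F_Q$. Let $\Gamma$ be their *graph product*: the free product of the $A_x$, modulo the relations that $A_x$ and $A_y$ commute whenever $x$ and $y$ are adjacent.

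A *syllable* $(x,c)$ is a nonzero element $c\in A_x$. A word in syllables is *reduced* if any two syllables with the same letter $x$ are separated by one whose letter clashes with $x$. Any word can be reduced by commuting and merging syllables, without increasing its length.

We use Green's normal form theorem [Gr]: two reduced words for the same element differ by a sequence of swaps of consecutive syllables with adjacent letters. In particular, all reduced words for $h\in\Gamma$ have the same length, denoted $|h|$.

For $h\ne1$, let $\mathrm{In}(h)$ be the set of letters that begin some reduced word for $h$.

**Lemma 11.** The set $\mathrm{In}(h)$ consists of one letter or of two adjacent letters. If $a\in A_x$ and $h,ha\ne1$, then $\mathrm{In}(h)\cap\mathrm{In}(ha)\ne\varnothing$.

*Proof.* If two different syllables can each come first, they must be swapped at some point, so their letters are adjacent. Since $\Lambda$ is bipartite, the first claim follows.

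For the second claim, we may assume that $a$ is nontrivial and, by symmetry, that $|h|\le|ha|$. Append $a$ to a reduced word for $h$. If the result is reduced, we are done. Otherwise, $a$ can be commuted back to the last $x$-syllable and merged with it. The two do not cancel, because $|ha|\ge|h|$. So $ha$ has a reduced word with the same sequence of letters as the word for $h$. ∎

### 4.2 A representation of constant dimension

**Lemma 12.** Let $\mathbb F\supseteq\mathbb F_Q$ be a field with at least as many elements as there are letters. There is an explicit injective homomorphism $\rho:\Gamma\to\mathrm{GL}_{10}(\mathbb F[X,Y])$ that sends each syllable to a matrix whose entries have degree at most one.

*Proof.* Give the letters distinct values $\theta_x\in\mathbb F$. Define a matrix $\mu$, indexed by letters, as follows.

- If $x,y$ are both vertices or both edges, put $\mu(x,y)=\theta_x-\theta_y$.
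- For a vertex $v$ and a free edge $e=uu'$, put $\mu(v,e)=\mu(e,v)=(\theta_v-\theta_u)(\theta_v-\theta_{u'})$.

Then $\mu(x,y)\ne0$ exactly when $x$ and $y$ clash. The four blocks of $\mu$ have ranks at most $2,2,3,3$, so $\mu$ has rank at most 10. Write $\mu(x,y)=\xi_x^{\mathsf T}\eta_y$ with $\xi_x,\eta_y\in\mathbb F^{10}$. These vectors are nonzero, because every letter clashes with some letter.

Put $T_x=\eta_x\xi_x^{\mathsf T}$. Then
$$T_{x_1}\cdots T_{x_r}\ne0\iff x_i\text{ clashes with }x_{i+1}\text{ for all }i<r. \tag{7}$$
Define $\rho(x,c)=\mathrm{Id}+cXT_x$ if $x$ is a vertex, and $\rho(x,c)=\mathrm{Id}+cYT_x$ if $x$ is an edge. By (7), $T_x^2=0$, and $T_xT_y=T_yT_x=0$ for adjacent $x,y$. So $\rho$ extends to a homomorphism.

To prove injectivity, take a nonempty reduced word. A *chain* is an increasing sequence of positions whose consecutive letters clash. By (7), when we expand the product that defines $\rho$ of the word, the nonzero terms other than $\mathrm{Id}$ correspond exactly to the nonempty chains. We will find a monomial to which only one chain contributes.

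The *height* of a position is the length of a longest chain ending there. If two positions have clashing letters, the later one is higher. If they have equal letters, their heights differ by at least two, because the word is reduced. Distinct letters of the same type always clash. This gives two facts.

1. Each height has at most one vertex position and at most one edge position.
2. Edge positions of heights $l$ and $l+1$ have clashing letters and occur in that order.

Let $L$ be the maximum chain length. In a chain of length $L$, the $l$-th position has height $l$. Given two such chains, form a new sequence as follows. At each height, take the edge position if either chain uses it, and otherwise take their common vertex position. Two consecutive choices either lie on one of the original chains or are both edge positions. By fact 2, the new sequence is a chain.

It follows that exactly one chain of length $L$ has the maximum number $b$ of edge positions. The coefficient of $X^{L-b}Y^b$ is therefore a single nonzero matrix. Since $L\ge1$, the word does not map to $\mathrm{Id}$. ∎

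### 4.3 Construction of $G$

Form $I'$ from $I$ by replacing each free edge $e=uv$ with the path $u,(u,e),(v,e),v$. Assign sets of letters to the vertices of $I'$ by
$$S(v)=\{v\},\qquad S((v,e))=\{v,e\}.$$
The sets at the two ends of any unpaid edge of $I'$ intersect. Let $\Gamma_z$ be the subgroup generated by the $A_x$ with $x\in S(z)$. Each of its at most $Q^2$ elements is a product of at most two syllables.

Let $\mathcal W\subseteq\Gamma$ consist of all products $k_0k_1\cdots k_r$, where $0\le r\le g$, $z_0,\dots,z_r$ is a walk in $I'$, and $k_i\in\Gamma_{z_i}$. The number of such expressions is at most
$$W=|V(I')|\,(g+1)D^gQ^{2g+2}.$$
Let $\mathbb F$ be the smallest extension of $\mathbb F_Q$ with $|\mathbb F|>(2g+2)W$, and apply Lemma 12.

For each $h\in\mathcal W\setminus\{1\}$, choose a nonzero entry of $\rho(h)-\mathrm{Id}$. Its degree is at most $2g+2$. The product of the chosen entries is a nonzero polynomial of degree less than $|\mathbb F|$, so it is nonzero at some point of $\mathbb F^2$. Find such a point by exhaustive search. Evaluating there gives a homomorphism $\bar\rho$ from $\Gamma$ to the finite group $\Omega=\mathrm{GL}_{10}(\mathbb F)$ such that
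$$h\in\mathcal W\text{ and }\bar\rho(h)=\mathrm{Id}\quad\Longrightarrow\quad h=1. \tag{8}$$
In particular, $|\bar\rho(A_x)|=Q$ for every letter $x$, since $A_x\subseteq\mathcal W$.

Put $K_z=\bar\rho(\Gamma_z)$. The vertices of $G$ are the pairs
$$z^\gamma=(z,\gamma K_z),\qquad z\in V(I'),\ \gamma\in\Omega.$$
For every paid edge $e=uv$ and every $\gamma$, add a separate edge $e^\gamma=u^\gamma v^\gamma$. For every unpaid edge $zz'$ of $I'$ and every $\gamma$, join $z^\gamma$ to $z'^\gamma$, keeping only one such edge for each pair of ends.

If $x\in S(z)\cap S(z')$, this last edge depends only on the coset $\gamma\bar\rho(A_x)$. So each of the $3m_0$ unpaid edges of $I'$ gives at most $|\Omega|/Q$ edges of $G$. This proves (a). Since $|\Omega|\le|\mathbb F|^{100}$, the running time is as claimed.

### 4.4 Proof of (b)

Take a path in $H$ from $s^\gamma$ to $t^\gamma$ with $r\le g$ edges. It projects to a walk $s=z_0,\dots,z_r=t$ in $I'$. For each $i$, choose $\gamma_i\in\Omega$ that gave rise to the $i$-th edge of the path. Put $\gamma_0=\gamma_{r+1}=\gamma$.

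Then $\gamma_i^{-1}\gamma_{i+1}\in K_{z_i}$ for $0\le i\le r$. Choose $k_i\in\Gamma_{z_i}$ with $\bar\rho(k_i)=\gamma_i^{-1}\gamma_{i+1}$. The product $k_0\cdots k_r$ lies in $\mathcal W$ and maps to $\mathrm{Id}$. By (8), it equals $1$ in $\Gamma$.

Follow the walk while maintaining a state $(z,h)\in V(I')\times\Gamma$, starting from $(s,1)$. At $z_i$, multiply $h$ on the right by $k_i$, one syllable at a time. Then move along the next edge, if there is one. There are at most $3r+2$ steps, and the last state is $(t,1)$.

Define the *shadow* of $(z,h)$ to be $S(z)$ if $h=1$, and $\mathrm{In}(h)$ otherwise. Every shadow consists of one letter or two adjacent letters. We compare consecutive shadows.

- **Multiplication by a syllable with letter $x\in S(z)$.** If $h=1$ before or after the step, both shadows contain $x$. Otherwise they intersect by Lemma 11.
- **A move with $h\ne1$.** The shadow does not change.
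- **A move along an unpaid edge with $h=1$.** The shadows $S(z)$ and $S(z')$ intersect.
- **A move along a paid edge $e=uv$ with $h=1$.** The shadows are $\{u\}$ and $\{v\}$. If this is the $i$-th edge, then $\gamma_i=\gamma\bar\rho(h)=\gamma$. Hence $e\in H_\gamma$.

The first shadow is $\{s\}$ and the last is $\{t\}$. We thus obtain an $s$–$t$ walk in the graph $\Lambda$ together with the edges $H_\gamma$. It takes at most one step inside each of at most $3r+3$ shadows, and it uses at most $r$ paid edges. This graph is $I[H_\gamma]$ with its free edges subdivided. So $s$ and $t$ have distance at most $4r+3$ in $I[H_\gamma]$. ∎

## 5. Proof of Theorem 2

Apply Proposition 6 to $\varphi$, and let $m_0$ be the number of free edges. Let $Q\ge2$ be the least power of two with $Q\ge3m_0/B$, so that $Q=\alpha^{O(1)}$. Apply Proposition 10 with $g=\alpha$. This takes time $N^{O(1)}$, because $(DQ)^g=\alpha^{O(\alpha)}$. The resulting graph $G$ has at most $B|\Omega|$ shared edges.

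Give every edge length one. Put a unit demand between $s^\gamma$ and $t^\gamma$ for every $(s,t)\in\mathcal D$ and every $\gamma\in\Omega$. Use $f(x)=\min\{x,1\}+x/U$. A routing that uses the edge set $H$ then costs
$$|H|+\frac1U\cdot(\text{total length of its paths}).$$

**If $\varphi$ is satisfiable,** take $P$ from Proposition 6. Use the shared edges and the edges $e^\gamma$ with $e\in P$. These are at most $2B|\Omega|$ edges, and they give each of the $UB|\Omega|$ demands a path of length $O(1)$. So $\mathrm{OPT}_f\le C_0B|\Omega|$ for an absolute constant $C_0$.

**If $\varphi$ is unsatisfiable,** the second assertion of Proposition 6 holds with probability at least $2/3$. Assume that it does, and suppose that some routing costs at most $\alpha B|\Omega|/4$. Since $\sum_\gamma|H_\gamma|\le|H|$, at least half of the indices $\gamma$ have $|H_\gamma|\le\alpha B$.

For each such $\gamma$, at least $UB/2$ pairs have distance more than $7\alpha\ge4\alpha+3$ in $I[H_\gamma]$. By Proposition 10(b), their paths in the routing have length more than $\alpha$. The cost therefore exceeds
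$$\frac1U\cdot\frac{|\Omega|}2\cdot\frac{UB}2\cdot\alpha=\frac{\alpha B|\Omega|}4,$$
a contradiction. Thus $\mathrm{OPT}_f>\alpha B|\Omega|/4$.

The instance has $n+k\le N^{O(1)}$, so $\Phi(n+k)=O(\alpha)$. Choose $c>0$ such that $c\,\Phi(n+k)\le\alpha/(4C_0)$.

Given a $c\,\Phi(n+k)$-approximation algorithm, answer "satisfiable" if the reduction aborts or the returned routing costs at most $\alpha B|\Omega|/4$. If the algorithm is deterministic, this test always accepts satisfiable formulas, and it rejects unsatisfiable ones with probability at least $2/3$. Then $\mathrm{NP}\subseteq\mathrm{coRP}$, which implies $\mathrm{NP}=\mathrm{ZPP}$. A randomized algorithm gives $\mathrm{NP}\subseteq\mathrm{BPP}$ in the same way. ∎
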